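\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\bR}{\mathbf R}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill$\Box$\medskip}
\newcommand{\rem}{\noindent{\it Remark. }}

\begin{document}

\title{Milnor $K$-theory and a weak version\\ of the Bass-Tate conjecture}
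\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Milnor $K$-groups $K_n^M(F)$ of a field of transcendence
degree $d$ over a finite field vanish once $n$ exceeds a bound depending
only on $d$. This gives Parshin's conjecture in a positive proportion of the
weights, for all smooth varieties over finite fields.
\end{abstract}

\section{Introduction}
For a field $F$, let $K_n^M(F)$ be the Milnor $K$-group of degree $n$,
generated by symbols $\{x_1,\dots,x_n\}$ with $x_i\in F^\times$. If $F$ is
finite, these groups are finite for $n>0$. If $F$ is the function field of a
curve over a finite field, Bass and Tate \cite{BT} showed that they are
torsion for $n>1$, and asked whether the pattern continues:

\begin{conjecture}\label{bt}
If $F$ has transcendence degree $d$ over $\F_p$, then $K_n^M(F)$ is torsion
for $n>d$.
\end{conjecture}

This follows from Parshin's conjecture that $K_i(X)_\Q=0$ for $i>0$ and $X$
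smooth and projective over a finite field, hence from the conjectures of Tate
and Beilinson \cite{G98}. It also follows from Geisser's integral version of
Kato's conjecture \cite{G07}, see Proposition \ref{kato}. Parshin's conjecture
is known for curves \cite{Ha} and for certain varieties of abelian type
\cite{So1,Ka}, which settles Conjecture \ref{bt} for some special surfaces.
By Milnor's exact sequence \cite{Mi}, the conjecture holds for $\F_p(x,y)$.
The same sequence shows that if $K_n^M(\F_p(x,y,z))$ is torsion, then so is
$K_{n-1}^M(F)$ for every $F$ of transcendence degree two. We are not aware of
any $n$ for which this was known.

In this paper, we prove the conjecture for all fields, with $d$ replaced by a
larger function of $d$:

\begin{theorem}\label{main}
If $F$ is a field of transcendence degree $d$ over $\F_p$, then
$$K_n^M(F)=0\qquad\text{for } n\geq 2^d+2d+3.$$
\end{theorem}

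The theorem is unconditional. It does not reach the conjectured bound, and we
prove neither Conjecture \ref{bt} itself nor Geisser's conjecture.

The vanishing spreads from Milnor $K$-theory to a sector of motivic
cohomology. Put $c=2^{d+1}+4d+8$.

\begin{theorem}\label{parshin}
Let $X$ be smooth of dimension $d\geq 1$ over a finite field. Then
$$H^a(X,\Z(n))=0\qquad\text{for } a\geq (1-\tfrac1c)\,n+2d+1.$$
In particular, the part of weight $n$ of $K_i(X)_\Q$ vanishes for
$n\geq \frac{c}{c+1}(i+2d+1)$.
\end{theorem}

The weights of $K_i(X)_\Q$ lie between $0$ and $i+d$, so for large $i$ the
theorem removes about $i/(c+1)$ of them. For general $X$, the cases of
Parshin's conjecture previously known to us are the weights $n\leq 1$, and the
groups which are generated by points and curves on $X$ (cf.\ \cite{Ak}).
Hiranouchi and Sugiyama \cite{HS} prove unique divisibility for a range of
higher Chow groups over finite fields, and obtain their vanishing under
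Parshin's conjecture. We deduce Theorem \ref{parshin} from a stability theorem
of slope greater than one for the rational homology of $GL_n(F)$, which
combines Theorem \ref{main} with work of Galatius, Kupers and Randal-Williams
\cite{GKR2}.

The proof of Theorem \ref{main} runs as follows. Let $A_1,\dots,A_r$ be
general sections of a large power of an ample line bundle on a model of $F$.
If $r$ is somewhat larger than $2^d$, there are many syzygies
$\sum A_iB_i=0$ in which the $B_i$ are sections of the same line bundle. Each
syzygy gives a relation between $2^r$ symbols whose entries are again such
sections. Over a finite field we thus obtain a finite system of linear
equations for the values of a homomorphism $K_r^M(F)\to\R$, and a mean square
estimate shows that it has no non-zero solution. An alteration and a
descending induction lead from these symbols to arbitrary ones. The use of
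relations of controlled degree goes back to \cite{Mi,BT}, and the positivity
argument is in the spirit of Garland's vanishing theorem \cite{Ga}.

\medskip
{\it Notation:} We write $A_\Q=A\otimes\Q$ for an abelian group $A$, and $k$
for an algebraic closure of $\F_p$. Motivic cohomology is denoted by
$H^a(-,\Z(n))$, so that $K_n^M(F)=H^n(F,\Z(n))$. For a family $(x_i)_{i\in S}$
in $F^\times$ indexed by an ordered set, $\{x_S\}$ is its symbol.

\section{Milnor $K$-groups}
The symbol is an alternating multilinear map from $F^\times_\Q$ to
$K_n^M(F)_\Q$; in particular it is unchanged if an entry is multiplied by a
root of unity. By \cite[Lemma 1.3]{Mi},
\begin{equation}\label{steinberg}
\{x_1,\dots,x_n\}=0\qquad\text{if } x_1+\dots+x_n=0.
\end{equation}
If $F'/F$ is algebraic, then $H^a(F,\Q(n))\to H^a(F',\Q(n))$ is injective by a
transfer argument. The following well-known lemma lets us pass from rational
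to integral statements.

\begin{lemma}\label{torsion}
If $F$ has transcendence degree $d$ over $\F_p$, then $H^a(F,\Z(n))$ is
torsion free for $a>d+2$ and $n>d$.
\end{lemma}

\proof
The $\ell$-torsion is a quotient of $H^{a-1}(F,\Z/\ell(n))$. For $\ell\neq p$
this group injects into Galois cohomology by the theorem of Rost and Voevodsky
\cite{Vo}, and $F$ has cohomological dimension at most $d+1$. For $\ell=p$ it
is zero or a subgroup of $\Omega^n_F=0$, by \cite{GL}.
\proofend

Geisser \cite[\S5]{G07} attaches to a scheme $Y$ over a finite field a complex
whose tensor product with $\Q$ has the term
$\bigoplus_{\dim y=s}K_s^M(k(y))_\Q$ in degree $s$, with the residue maps as
differentials. He conjectures that it is exact in positive degrees if $Y$ is
smooth and proper.

\begin{proposition}\label{kato}
Geisser's conjecture implies Conjecture \ref{bt}.
\end{proposition}

\proof
We use induction on $d$. By \cite{dJ} we can assume that $F$ is the function
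field of a smooth projective $X$ over a finite field. For $n>d$, a class in
$K_n^M(F)_\Q$ has trivial residues on $X$ by the induction hypothesis. Its
pull-back to $Y=X\times\P^{n-d}$ is then a cycle in the top degree of the
complex of $Y$, hence zero, and the pull-back is injective.
\proofend

\subsection{General position}
We say that sections of a line bundle on a variety of dimension $d$ are
{\it in general position} if they are non-zero and no $d+1$ of them have a
common zero. We view sections as rational functions by trivializing the line
bundle at the generic point.

\begin{proposition}\label{position}
Fix $d\geq1$ and $n$. Suppose that $\{\theta_1,\dots,\theta_n\}=0$ in
$K_n^M(k(X))_\Q$ whenever $X$ is an integral $k$-scheme with a finite
surjective map $\pi:X\to(\P^1)^d$, and the $\theta_i$ are sections of
$\pi^*\O(1,\dots,1)$ in general position. Then $K_n^M(F)_\Q=0$ for all fields
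$F$ of transcendence degree $d$ over $\F_p$.
\end{proposition}

\proof
Consider a symbol $\{f_1,\dots,f_n\}$. We may assume that $F$ is finitely
generated over $k$, and we may replace it by a finite extension. By
\cite[Thm.~4.1]{dJ}, we can assume that $F$ is the function field of a smooth
projective $Y$, and that the divisors of the $f_i$ are supported on a strict
normal crossings divisor with components $D_j$. Since $k^\times$ is torsion,
$F^\times_\Q$ is the kernel of $\Div(Y)_\Q\to\Pic(Y)_\Q$.

Choose very ample classes $G_1,\dots,G_\rho$ which are linearly independent in
$\Pic(Y)_\Q$ and whose span contains all $D_j$, say $D_j=\sum_ac_{ja}G_a$ in
$\Pic(Y)_\Q$. Choose $n$ general members $G_{a,1},\dots,G_{a,n}$ of each class.
Then no $d+1$ of the divisors $D_j$, $G_{a,i}$ have a common point. Put
$$\bar G_a=\frac1n\sum_iG_{a,i},\qquad
u_j=D_j-\sum_ac_{ja}\bar G_a\in F^\times_\Q.$$
Because the $G_a$ are independent, each $f_i$ is a linear combination of the
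$u_j$. So it suffices to treat $\{u_{j_1},\dots,u_{j_n}\}$ for distinct
$j_1,\dots,j_n$.

Let $\tau_1,\dots,\tau_\rho$ be independent, uniformly distributed
permutations of $\{1,\dots,n\}$. We claim that $u_{j_1}\wedge\dots\wedge u_{j_n}$
is the mean value of
\begin{equation}\label{mean}
\bigwedge_{i=1}^n\Big(D_{j_i}-\sum_ac_{j_ia}G_{a,\tau_a(i)}\Big).
\end{equation}
This can be checked in $\Lambda^n\Div(Y)_\Q$, by expanding both products. If
the same index $a$ is chosen in the factors $i$ and $l$, then composing
$\tau_a$ with the transposition $(i\,l)$ changes the sign of the term. Its mean
is therefore zero, as is $\bar G_a\wedge\bar G_a$. In the remaining terms the
random factors are independent, with means $\bar G_a$. This proves the claim.

The factors of \eqref{mean} lie in $F^\times_\Q$, and each of the divisors
$D_j$, $G_{a,i}$ occurs in at most one of them. Hence it suffices to treat
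symbols $\{g_1,\dots,g_n\}$ such that no point lies on more than $d$ of the
divisors of the $g_i$. Let $E_i$ and $E_i'$ be the divisors of zeros and poles
of $g_i$. Choose a very ample $L$ such that all $L(-E_i)$ are very ample, and
general divisors $H_i\in|L(-E_i)|$. Then $g_i=\theta_i/\theta_i'$ for sections
of $L$ with divisors $E_i+H_i$ and $E_i'+H_i$. Thus $\{g_1,\dots,g_n\}$ is a
signed sum of symbols of $n$ sections of $L$ in general position.

Finally, $d+1$ general sections of $L$ define a finite map $Y\to\P^d$. The
symmetrization map $(\P^1)^d\to\P^d$ is finite, and pulls $\O(1)$ back to
$\O(1,\dots,1)$. Let $X$ be a reduced irreducible component of dimension $d$
of $Y\times_{\P^d}(\P^1)^d$. The sections remain in general position on $X$,
so the hypothesis applies.
\proofend

\section{Syzygies}
In this section and the next, we fix $d\geq1$ and a finite surjective map
$\pi:X\to(\P^1)^d$ with $X$ integral. Let
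$$F=k(X),\qquad L=\pi^*\O(1,\dots,1),\qquad R_N=H^0(X,L^{\otimes N}).$$
A generic trivialization of $L$ embeds the $R_N$ into $F$, compatibly with
products. We put
$$m=2^d+d,\qquad r=m+2.$$

\begin{lemma}\label{generate}
For all large $N$, there are $A_1,\dots,A_m\in R_N$ with
$\sum_iA_iR_N=R_{2N}$.
\end{lemma}

For projective space in characteristic zero, a related statement with $2^d$
forms is used in \cite{FOS}.

\medskip
\proof
Let $P_N=H^0((\P^1)^d,\O(N,\dots,N))$, with basis the monomials $t^u$,
$u\in[0,N]^d$. Since $\pi$ is finite, there is $C\geq1$ with $R_M=P_{M-C}R_C$
for all $M\geq C$. So it suffices to find $A_i\in P_N$ with
$\sum A_iP_{N-C}=P_{2N-C}$. Assume that $N\geq(3^{d-1}+1)C$.

Let $J$ be the set of integers strictly between $N-C$ and $N$. For
$0\leq i\leq d$, let $S_i\subset P_{2N-C}$ be spanned by the $t^u$ with
$u_l\notin J$ for all $l>i$. Then $S_d=P_{2N-C}$, and $S_0$ is the sum of the
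$2^d$ spaces $t^vP_{N-C}$ with $v\in\{0,N\}^d$. It remains to find, for
$i=1,\dots,d$, an element $b_i\in P_N$ with $S_i\subset S_{i-1}+b_iP_{N-C}$.

Let $v^1,\dots,v^s$ be the vectors with $v_l\in\{0,C,N\}$ for $l<i$, with
$v_i=0$, and with $v_l\in\{0,N\}$ for $l>i$. Then $s\leq3^{d-1}$, and we put
$$b_i=\sum_{\nu=1}^st_i^{\nu C}\,t^{v^\nu}\in P_N.$$
Let $t^u\in S_i$ with $u_i\in J$. We can choose $\nu$ such that
$y_l=u_l-v_l^\nu$ lies in $[0,N-C]$ for all $l\neq i$. Also $y_i=u_i-\nu C$
lies in $[0,N-C]$. Then $t^u$ is one of the terms of $b_it^y$. In every other
term the $i$th exponent differs from $u_i$ by a non-zero multiple of $C$, and
so is not in $J$. For $l>i$, its $l$th exponent is $y_l$ or $N+y_l$, which is
not in $J$ either. Hence $b_it^y-t^u\in S_{i-1}$.
\proofend

We fix $N$ for which the lemma holds.

\begin{definition}
A tuple $A=(A_1,\dots,A_r)\in R_N^r$ is good if its entries are non-zero and
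$\sum_{i\in S}A_iR_N=R_{2N}$ for every set $S$ of $m$ indices. A syzygy of $A$
is a tuple $B\in R_N^r$ with $\sum A_iB_i=0$.
\end{definition}

By Lemma \ref{generate}, the good tuples form a dense open subset of $R_N^r$.
For $I\subset\{1,\dots,r\}$, we write $(A,B)_I$ for the tuple whose $i$th entry
is $B_i$ if $i\in I$, and $A_i$ otherwise.

Choose bases of $R_N$ and $R_{2N}$, of cardinality $h$ and $h'$, and let
$\F_q\subset k$ be any finite field containing the structure constants of the
multiplication $R_N\times R_N\to R_{2N}$. Let $V\subset R_N$ be the
$\F_q$-span of the basis.

\begin{lemma}\label{syzygy}
A good tuple $A\in V^r$ has $q^{rh-h'}$ syzygies $B\in V^r$. The proportion of
them for which some $(A,B)_I$ is not good is at most $\kappa/q$, where $\kappa$
depends only on $r$ and $h'$.
\end{lemma}

\proof
The syzygies form the kernel of a surjective linear map, which gives the first
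statement. For any collection of disjoint pairs of indices $(a,b)$, we obtain
a syzygy by putting $B_a=A_b$ and $B_b=-A_a$ for each pair, and $B_i=0$
otherwise. In particular, each condition $B_i=0$ defines a proper subspace of
the syzygies.

Now fix $I$ and a set $S$ of $m$ indices. Divide $S\cap I$ into pairs, using
one additional index outside $S$ if $|S\cap I|$ is odd. For the corresponding
syzygy, the entries of $(A,B)_I$ with indices in $S$ are, up to sign, $m$
entries of $A$ with distinct indices. So their multiples span $R_{2N}$. Hence
some $h'\times h'$ minor of the multiplication map is a non-zero polynomial,
of degree at most $h'$, on the space of syzygies. Such a polynomial vanishes on
a proportion at most $h'/q$ of the $\F_q$-points. Now sum over $I$ and $S$.
\proofend

\section{Vanishing of symbols}
\subsection{Heisenberg groups}
For complex functions on a finite set $W$, we put
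$\langle f,g\rangle=\sum_{w\in W}f(w)\overline{g(w)}$. The following estimate
is familiar from work on Kazhdan's property (T), see \cite{EJ}.

\begin{lemma}\label{heis}
Let $x,y,z$ be three actions of the additive group of $\F_q$ on $W$, such that
$z$ commutes with $x$ and $y$, and $x(s)y(t)=z(st)y(t)x(s)$. If $f$ is
invariant under $x$ and $g$ is invariant under $y$, then for all $u\in\F_q$,
$$|\langle f\circ z(u),g\rangle-\langle f,g\rangle|
\leq2q^{-1/2}\,\|f\|\,\|g\|.$$
\end{lemma}

\proof
Write $f=\sum f_\chi$ and $g=\sum g_\chi$, where $\chi$ runs through the
characters of $\F_q$, and $z(u)$ acts on $f_\chi$ and $g_\chi$ by $\chi(u)$.
Then $f_\chi$ is invariant under $x$, and $g_\chi$ under $y$. We have
$$(g_\chi\circ x(s))\circ y(t)=\chi(st)\,g_\chi\circ x(s).$$
So for $\chi\neq1$, the $q$ functions $g_\chi\circ x(s)$ are pairwise
orthogonal. All of them have the same inner product with $f_\chi$, and Bessel's
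inequality gives
$|\langle f_\chi,g_\chi\rangle|\leq q^{-1/2}\|f_\chi\|\,\|g_\chi\|$. The
difference in the lemma is
$\sum_{\chi\neq1}(\chi(u)-1)\langle f_\chi,g_\chi\rangle$, and we conclude by
the Cauchy-Schwarz inequality.
\proofend

\subsection{Good tuples}
\begin{theorem}\label{good}
If $A\in R_N^r$ is good, then $\{A_1,\dots,A_r\}=0$ in $K_r^M(F)_\Q$.
\end{theorem}

\proof
Let $\beta:K_r^M(F)\to\R$ be a homomorphism. A given tuple lies in $V^r$ for
arbitrarily large $q$, so it suffices to show that, for large $q$, the function
$$\phi:V^r\to\R,\qquad \phi(A)=\begin{cases}
\beta\{A_1,\dots,A_r\}&\text{if $A$ is good},\\ 0&\text{otherwise},
\end{cases}$$
is zero. Note that $\phi$ changes sign if two entries are exchanged, and is
unchanged if an entry is replaced by its negative.

Consider the finite set
$$W=\Big\{(A,B)\in V^r\times V^r\;\Big|\;\sum A_iB_i=0\Big\}$$
and the functions $\phi_I(A,B)=\phi((A,B)_I)$ on $W$. Exchanging $A_i$ and
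$B_i$ is an involution of $W$, and these involutions permute the $\phi_I$
transitively. By Lemma \ref{syzygy}, all $\phi_I$ have
$$\|\phi_I\|^2=q^{rh-h'}\sum_{A\in V^r}\phi(A)^2=:E.$$
We estimate the norm of $\sum_I\phi_I$ from both sides.

\medskip
{\it Upper bound.} Let $W'\subset W$ be the set of $(A,B)$ for which some
$(A,B)_I$ is not good. Outside $W'$, multilinearity and \eqref{steinberg} give
$$\sum_I\phi_I(A,B)=\beta\{A_1B_1,\dots,A_rB_r\}=0.$$
By Lemma \ref{syzygy}, $\sum_{w\in W'}\phi_\emptyset(w)^2\leq\kappa E/q$. The
same holds for every $\phi_I$, because $W'$ is stable under the involutions.
Hence
\begin{equation}\label{upper}
\Big\|\sum_I\phi_I\Big\|^2\leq2^r\sum_I\sum_{w\in W'}\phi_I(w)^2
\leq4^r\kappa\,q^{-1}E.
\end{equation}

{\it Lower bound.} We claim that
\begin{equation}\label{cross}
\langle\phi_I,\phi_{I'}\rangle\geq-3q^{-1/2}E\qquad\text{for } I\neq I'.
\end{equation}
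Using the involutions and a permutation of the indices, we can assume that
$I=\emptyset$ and $I'=\{1,\dots,j\}$ with $j\geq1$.

Suppose that $j\leq2$. If $A$ is good, then $\sum_{i>j}A_iR_N=R_{2N}$, because
$r-j\geq m$. So any $B_1,\dots,B_j\in V$ can be completed to a syzygy of $A$ in
exactly $q^{(r-j)h-h'}$ ways. Therefore
$$\langle\phi_\emptyset,\phi_{I'}\rangle=q^{(r-j)h-h'}
\sum_{A_{j+1},\dots,A_r}\Big(\sum_{A_1,\dots,A_j}\phi(A)\Big)^2\geq0.$$

Suppose that $j\geq3$. For $(a,b)=(1,2)$ or $(2,1)$, consider the following
transformations, which leave all other entries unchanged:
\begin{align*}
x(s):&\quad B_b\mapsto B_b+sA_3,& B_3&\mapsto B_3-sA_b,\\
y(t):&\quad A_a\mapsto A_a+tB_3,& A_3&\mapsto A_3-tB_a,\\
z_{ab}(u):&\quad A_a\mapsto A_a+uA_b,& B_b&\mapsto B_b-uB_a.
\end{align*}
They preserve $\sum A_iB_i$, so they define three actions of $\F_q$ on $W$.
Direct substitution shows that $z_{ab}$ commutes with $x$ and $y$, and that
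$x(s)y(t)=z_{ab}(st)y(t)x(s)$.

The function $g=\phi_{I'}$ does not involve $A_1,A_2,A_3$, so it is invariant
under $y$. A function $f$ which depends only on $A$ is invariant under $x$, and
$f\circ z_{ab}(u)$ again depends only on $A$. We can therefore apply Lemma
\ref{heis} three times, starting from $f=\phi_\emptyset$. For
$\omega=z_{12}(1)z_{21}(-1)z_{12}(1)$, we obtain
$$|\langle\phi_\emptyset\circ\omega,g\rangle-\langle\phi_\emptyset,g\rangle|
\leq6q^{-1/2}E.$$
But $\omega$ replaces $(A_1,A_2)$ by $(A_2,-A_1)$ and fixes the other $A_i$, so
that $\phi_\emptyset\circ\omega=-\phi_\emptyset$. This proves \eqref{cross}.

\medskip
Combining \eqref{upper} and \eqref{cross}, we get
$$(2^r-3\cdot4^rq^{-1/2})\,E\leq4^r\kappa\,q^{-1}E.$$
Since $\kappa$ is independent of $q$, this forces $E=0$ for large $q$.
\proofend

\subsection{Arbitrary symbols}
\begin{proposition}\label{special}
If $\theta_1,\dots,\theta_n\in R_1$ are in general position and $n\geq r+d+1$,
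then $\{\theta_1,\dots,\theta_n\}=0$ in $K_n^M(F)_\Q$.
\end{proposition}

\proof
Any $d+1$ of the $\theta_i$ generate $L$. By Serre's vanishing theorem, we can
take $N$ so large that, in addition to Lemma \ref{generate},
\begin{equation}\label{serre}
\sum_{i\in T}\theta_iR_N=R_{N+1}\qquad\text{whenever } |T|\geq d+1.
\end{equation}
Call a tuple in $R_N^j$, $0\leq j\leq r$, admissible if it can be completed to
a good tuple. We show by descending induction on $j$ that
$$\{\theta_S\}\cdot\{A_1,\dots,A_j\}=0$$
for every set $S$ of $n-j$ indices and every admissible $A\in R_N^j$. The case
$j=r$ follows from Theorem \ref{good}, and the case $j=0$ is the proposition.

Let $j<r$, and consider the $k$-vector space
$$U=\Big\{C\in R_N^S\;\Big|\;\sum_{i\in S}\theta_iC_i=0\Big\}.$$
Let $I\subset S$ have at most $r-j$ elements. Then $|S-I|\geq n-r\geq d+1$, so
the projection $U\to R_N^I$ is surjective by \eqref{serre}. The $C_I\in R_N^I$
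for which $(A,C_I)$ is admissible form a dense open set. Hence there is
$C\in U$ such that $(A,C_I)$ is admissible for all such $I$; in particular all
$C_i$ are non-zero. By \eqref{steinberg}, the symbol of the $\theta_iC_i$,
$i\in S$, vanishes. Expanding it, we obtain
$$\{\theta_S\}\cdot\{A_1,\dots,A_j\}=\sum_{\emptyset\neq I\subset S}
\pm\{\theta_{S-I}\}\cdot\{A_1,\dots,A_j\}\cdot\{C_I\}.$$
The terms with $|I|\leq r-j$ vanish by the induction hypothesis. The other
terms are multiples of the symbol of a good tuple, and vanish by Theorem
\ref{good}.
\proofend

We can now prove the first theorem of the introduction.

\medskip
\proof (Theorem \ref{main})
We have $r+d+1=2^d+2d+3$. So $K_n^M(F)$ is torsion by Propositions
\ref{position} and \ref{special} if $d\geq1$, and trivially if $d=0$. It is
torsion free by Lemma \ref{torsion}.
\proofend

\rem
The ratio $\dim R_{2N}/\dim R_N$ tends to $2^d$, so Lemma \ref{generate} is
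false for $m<2^d$. The argument in its present form can therefore not reach the
bound of Conjecture \ref{bt}.

\section{General linear groups}
Let $F$ be an infinite field, and consider the rational $E_\infty$-algebra
$$\bR=\bigoplus_{n\geq0}C_*(BGL_n(F),\Q)$$
defined by block sum. It is bigraded by the rank $n$ and the degree $i$. We use
two theorems.

\medskip
a) (Suslin \cite{Su}, Nesterenko-Suslin \cite{NS}) The group
$H_i(GL_n(F),GL_{n-1}(F);\Q)$ vanishes for $i<n$, and is isomorphic to
$K_n^M(F)_\Q$ for $i=n$.

\smallskip
b) (Galatius, Kupers and Randal-Williams \cite{GKR2}) The $E_\infty$-homology
of $\bR$ vanishes in bidegrees $(n,i)$ with $i<2n-2$.

\medskip
A stability range of slope greater than one is obtained in \cite{GKR2} when
$K_2(F)$ is torsion. A standard nilpotence argument shows that the vanishing of
Milnor $K$-theory in any one degree is enough.

\begin{theorem}\label{stable}
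Let $F$ be an infinite field such that $K_n^M(F)_\Q=0$ for $n\geq n_0$, and put
$c=2(n_0+1)$. Then
$$H_i(GL_n(F),GL_{n-1}(F);\Q)=0\qquad\text{for } i+1\leq(1+\tfrac1c)\,n.$$
\end{theorem}

\proof
We replace $\bR$ by a minimal model, that is, by a differential graded algebra
which is free graded-commutative on its $E_\infty$-homology \cite{GKR1}. The
generators have rank at least one. There is exactly one generator $\sigma$ in
bidegree $(1,0)$, and multiplication by $\sigma$ is the stabilization map. Let
$\bA=\bR/\sigma\bR$. Its homology in bidegree $(n,i)$ is the group in the
theorem.

Call $e=i-n$ the excess. The differential preserves the rank and lowers the
excess by one. By b), all generators of $\bA$ have excess $e\geq0$. So $\bA$ is
connective for the grading by excess, and we can form the truncations of
$\bA$-modules for this grading. Its homology $H_0$ in excess zero is
concentrated in ranks less than $n_0$, by a).

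In what follows, tensor products are derived. If $M$ is the space of generators
of $\bA$, then $\Q\otimes_\bA\Q$ is computed by a complex with underlying space
$\Sym(M[1])$. An element of $M[1]$ of rank one has excess at least one, and an
element of rank $n\geq2$ has excess at least $n-1$. Hence the homology of
$\Q\otimes_\bA\Q$ lies in the region $n\leq2e$.

Let $\mathfrak a$ be the augmentation ideal of $\bA$, and let $\mathfrak a_s$
be its $s$th tensor power over $\bA$. The module $\Q\otimes_\bA\mathfrak a$ is
the fiber of $\Q\to\Q\otimes_\bA\Q$, so its homology lies in the region
$n\leq2(e+1)$. The cone of $\mathfrak a_{s+1}\to\mathfrak a_s$ is
$$\Q\otimes_\bA\mathfrak a_s=(\Q\otimes_\bA\mathfrak a)^{\otimes s},$$
and has homology in the region $n\leq2(e+s)$. By induction, the cone of
$\mathfrak a_t\to\bA$ has homology in the region $n\leq2(e+t-1)$.

The module $\mathfrak a_{n_0}$ is built from free modules on generators of rank
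at least $n_0$. So the composition $\mathfrak a_{n_0}\to\bA\to H_0$ is zero in
the derived category, and $\mathfrak a_{n_0}\to\bA$ factors through
$\tau_{\geq1}\bA$. Fix $e\geq0$ and let $t=(e+1)n_0$. Then
$\mathfrak a_t\to\bA$ factors through the $(e+1)$st tensor power of
$\tau_{\geq1}\bA$ over $\bA$, which has no homology in excess at most $e$. Thus
the homology of $\bA$ in excess $e$ injects into that of the cone of
$\mathfrak a_t\to\bA$. It can therefore be non-zero only in ranks
$$n\leq2(e+(e+1)n_0-1)<c\,(e+1).$$
The hypothesis on $(n,i)$ is equivalent to $n\geq c\,(e+1)$.
\proofend

By Theorem \ref{main}, this applies with $c=2^{d+1}+4d+8$ to all infinite
fields of transcendence degree at most $d$ over $\F_p$. We use this value of
$c$ from now on.

\section{Motivic cohomology}
\begin{corollary}\label{fields}
If $F$ has transcendence degree at most $d$ over $\F_p$, then
$H^a(F,\Q(n))=0$ for $n\geq0$ and $a\geq(1-\frac1c)\,n+1$.
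\end{corollary}

\proof
After an algebraic extension, we can assume that $F$ is infinite. We can also
assume that $a\leq n$, since the group vanishes otherwise. Put $i=2n-a$, so that
$i>0$ and $i+1\leq(1+\frac1c)\,n$. By Theorem \ref{stable}, applied to $n$ and
to all larger ranks, the map $H_i(GL_{n-1}(F),\Q)\to H_i(GL(F),\Q)$ is
surjective.

We now compare rank and weight as in \cite{So2}. The universal Chern class
$c_n$ induces a map \cite{Gi}
$$H_i(GL(F),\Q)\to H^{2n-i}(F,\Q(n)).$$
It vanishes on the image of the homology of $GL_{n-1}(F)$, hence it is zero.
Its composition with the Hurewicz map is $(-1)^{n-1}(n-1)!$ times the $n$th
component of the Chern character on $K_i(F)_\Q$, which is surjective
\cite{Bl,Le}.
\proofend

\proof (Theorem \ref{parshin})
The group vanishes for $a>2n$. If $a\leq2n$, then the hypothesis implies that
$n>d$. By the coniveau spectral sequence, it suffices to show that
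$$H^{a-2s}(k(x),\Z(n-s))=0$$
for every point $x\in X$ of codimension $s$. Here $k(x)$ has transcendence
degree $d-s$, and
$$a-2s\geq(1-\tfrac1c)\,n+1+2(d-s).$$
The group is torsion by Corollary \ref{fields}. Since $(1-\frac1c)\,n>1$, we
have $a-2s>d-s+2$. As also $n-s>d-s$, the group is torsion free by Lemma
\ref{torsion}. The last statement of the theorem follows because the part of
weight $n$ of $K_i(X)_\Q$ is $H^{2n-i}(X,\Q(n))$ \cite{Bl,Le}.
\proofend

\end{document}
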